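\documentclass[10pt, reqno]{amsart}
\usepackage{amssymb,latexsym}
\usepackage{eucal}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\e}{\varepsilon}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ft}{\mathbb{F}_2}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Uniform Versions of the Andrews--Curtis Conjecture]
{On Uniform Versions of the Andrews--Curtis Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Andrews--Curtis conjecture, with or without stabilizations, does not hold uniformly. There are two-generator balanced presentations of the trivial group in which each generator is a product of at most eight conjugates of the relators and their inverses, but which need arbitrarily many Andrews--Curtis operations, even when conjugations and stabilizations are free of charge. We also show that stabilizations cannot be eliminated uniformly. There are two-generator presentations which are trivialized by sixteen multiplications after one stabilization, while without stabilizations no bounded number of multiplications suffices, even when conjugations and automorphisms are free of charge. The conjecture itself remains open.
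\end{abstract}
\maketitle

\section{Introduction}

The conjecture of Andrews and Curtis \cite{AC65}, \cite{AC66} predicts that the relators of a balanced presentation of the trivial group can always be turned into the generators by inverting, multiplying and conjugating them. Its hypothesis says that every generator is a product of conjugates of the relators and their inverses. A natural plan of proof is therefore to convert these products into a sequence of operations by induction on the number of factors. In this paper, we show that no such conversion can use a number of operations depending only on the number of factors, whether or not stabilizations are allowed. We also show that stabilizations cannot be removed from a sequence of operations at a cost depending only on the length of the sequence.

\medskip

Let $\FF(\A)$ be the free group over an alphabet $\A=\{a_1,\dots,a_n\}$. We identify its elements with reduced words and write $[U,V]:=UVU^{-1}V^{-1}$. The following operations apply to a tuple $\W=(W_1,\dots,W_n)$ of elements of $\FF(\A)$, or of any other group.
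\begin{enumerate}
\item[(T1)] Replace an entry $W_i$ by $W_i^{-1}$.
\item[(T2)] Replace an entry $W_i$ by $W_iW_j$, where $j\ne i$.
\item[(T3)] Replace an entry $W_i$ by $GW_iG^{-1}$, where $G$ is any element of the group.
\end{enumerate}
For free groups, one also considers {\em stabilizations}.
\begin{enumerate}
\item[(T4)] Adjoin a new letter to the alphabet and, as a new entry, to the tuple, or undo such a step.
\end{enumerate}
Operations (T2) will be called {\em multiplications}, and the {\em cost} of a sequence of operations is the number of multiplications in it. A {\em trivialization} of a balanced presentation
\begin{equation}\label{e1}
\PP=\langle\, a_1,\dots,a_n \,\|\, R_1,\dots,R_n\,\rangle
\end{equation}
is a sequence of operations that takes $(R_1,\dots,R_n)$ to the tuple of all letters, in some order. Let $d(\PP)$ be the least cost of a trivialization by (T1)--(T3), and let $d_s(\PP)$ be the least cost of a trivialization by (T1)--(T4). Either number is $\infty$ if there is no such trivialization. The Andrews--Curtis conjecture, or {\em AC-conjecture}, says that $d(\PP)<\infty$ whenever $\PP$ defines the trivial group. The {\em AC-conjecture with stabilizations} says the same of $d_s(\PP)$.

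When $\PP$ defines the trivial group, let $\Area(\PP)$ be the least $k$ such that each $a_i$ is a product of at most $k$ conjugates of $R_1^{\pm1},\dots,R_n^{\pm1}$. Along a trivialization, a multiplication at most doubles the number of conjugates of the original relators needed to express the entries, where added letters are set equal to $1$. Hence
\begin{equation}\label{e2}
\log_2\Area(\PP)\le d_s(\PP)\le d(\PP).
\end{equation}
By the {\em uniform AC-conjecture} in rank $n$ we mean a converse to \eqref{e2}: {\em there is a function $f\colon\mathbb N\to\mathbb N$ such that $d(\PP)\le f(\Area(\PP))$ for every presentation \eqref{e1} of the trivial group.} The version with stabilizations has $d_s$ in place of $d$. Nothing is assumed about the growth or the computability of $f$. Note that neither side of this inequality charges for the length of a conjugating word.

Our main result is the following.

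\begin{thm}\label{t1}
Let $\ell\ge1$, $m=2^\ell$, $c=x^6y^{-6}$, and
$$
\PP_\ell=\langle\, x,y \,\|\, x^2y^{-3},\ c^{m}xc^{-m}y^{-1}\,\rangle .
$$
Then $\PP_\ell$ defines the trivial group, $\Area(\PP_\ell)\le 8$, $d(\PP_\ell)\le 4m+3$, and
$$
\frac{\ell}{140}-2\ \le\ d_s(\PP_\ell)\ \le\ 12\ell+29 .
$$
\end{thm}

We record three consequences.

\begin{cor}\label{c1}
The uniform AC-conjecture is false in every rank $n\ge2$, both with and without stabilizations. It is false even for the presentations that satisfy the AC-conjecture.
\end{cor}

\begin{cor}\label{c2}
After one empty relator is appended to $\PP_\ell$, the relators can be brought to $(1,x,y)$ at cost at most $13$. Thus a single redundant relator cannot be replaced by any number of stabilizations at a cost bounded in terms of the original cost.
\end{cor}

\begin{cor}\label{c3}
The AC-conjecture, with or without stabilizations, fails in an elementary extension of $\FF(x,y)$. More precisely, let $F^*$ be the ultrapower of $\FF(x,y)$ over a nonprincipal ultrafilter on $\mathbb N$. There is a pair $(R,S)$ with the same normal closure in $F^*$ as $(x,y)$ such that, for every $j\ge0$, the tuple $(R,S,b_1,\dots,b_j)$ cannot be brought to $(x,y,b_1,\dots,b_j)$ by operations (T1)--(T3) in the free product $F^* * \FF(b_1,\dots,b_j)$.
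\end{cor}

The role of stabilizations was examined by Ivanov \cite[Sect.~4]{Iv}. He showed that they are indispensable if multiplications are restricted to those in which one factor cancels completely. We compare $d$ and $d_s$ with no restriction on multiplications. In Theorem~\ref{t2}, we give two-generator presentations $\QQ_\ell$ of the trivial group with
$$
d_s(\QQ_\ell)\le16 \quad\mbox{and}\quad d(\QQ_\ell)\ge \ell/60-9 .
$$
The upper bound uses only one new letter, and the lower bound survives when automorphisms of $\FF(x,y)$ may be applied at no cost.

\smallskip

Very long trivializations are known to be unavoidable. Bridson \cite{Br} and Lishak \cite{Li} proved lower bounds that grow like a tower of exponentials in the length of the presentation, and it is shown in \cite[Corollary~D]{Un} that there is no recursive upper bound in terms of the length. These results are much stronger than ours as functions of the length. However, they are deduced from lower bounds on area, as in \eqref{e2}, and so they measure the difficulty of proving by any derivation that the group is trivial. Theorem~\ref{t1} measures an additional difficulty caused by the operations themselves. To our knowledge, it gives the first unbounded lower bound on $d$ or $d_s$ for presentations of bounded area. In the positive direction, Lackenby \cite{La} proved the AC-conjecture for thickenable presentations.

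Actual inequivalences have been found in other settings. Barmak \cite{Ba} gave two presentations of $\Z\times\Z$ whose complexes have the same simple homotopy type but which are not related by (T1)--(T3) and automorphisms. Sadofschi Costa \cite{SC} disproved the relative version of the conjecture, in which some relators must stay fixed. In the present paper the group is trivial and all relators may change.

By results of Myasnikov \cite{My} and of Borovik, Lubotzky and Myasnikov \cite{BLM}, homomorphisms from $\FF(\A)$ to solvable or finite groups yield no obstruction to trivializations. Our obstructions nevertheless come from solvable groups. We use maps that are multiplicative only on the products occurring in a given trivialization, and that see a large power $c^m$ as a new element commuting with $c$. Treating large exponents as independent parameters is an idea from the theory of equations in free groups, see Lyndon \cite{Ly} and Bulitko \cite{Bu}, and the definition of our maps resembles that of Rolli's quasimorphisms \cite{Ro}. The determinant that we then compute is of the kind used by Metzler \cite{Me} and Lustig \cite{Lu}. The presentations $\PP_\ell$ are variations on those of Akbulut and Kirby \cite{AK}.

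In Sect.~2, we construct these maps and prove Theorem~\ref{t1} and its corollaries. In Sect.~3, we apply the same maps to stabilizations.

\section{Proofs of Theorem~\ref{t1} and Corollaries~\ref{c1}--\ref{c3}}

We begin with the upper bounds. Given a set of words, write $U\sim_kV$ {\em modulo} this set if $UV^{-1}$ is a product of at most $k$ conjugates of its members and their inverses. This relation is preserved when both sides are inverted or are multiplied by the same words, and the indices add along a chain. If $W_i\sim_kW$ modulo the other entries of a tuple, then $W_i$ can be replaced by $W$ at cost at most $k$.

\begin{lem}\label{L1}
The presentation $\PP_\ell$ defines the trivial group, $\Area(\PP_\ell)\le8$, $d(\PP_\ell)\le4m+3$, and $d_s(\PP_\ell)\le12\ell+29$.
\end{lem}

\begin{proof}
Set $T:=c^m$, $R:=x^2y^{-3}$ and $S:=TxT^{-1}y^{-1}$. Modulo $R$ we have $c\sim_2x^2$. Hence, modulo $R$ and $S$,
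$$
y^2\ \sim_2\ Tx^2T^{-1}\ \sim_2\ TcT^{-1}=c\ \sim_2\ x^2\ \sim_1\ y^3 .
$$
Thus $y\sim_71$. Since $x\sim_1T^{-1}yT$, we get $x\sim_81$, and then $c\sim_{18}1$.

Modulo $R$ we have $T\sim_{2m}x^{2m}$, so $S\sim_{4m}xy^{-1}$. The pair $(R,xy^{-1})$ is brought to $(y,x)$ at cost $3$. This proves the bound on $d(\PP_\ell)$.

Now adjoin letters $b_0,\dots,b_\ell$. For $U\in\FF(x,y)$, let
$$
\B(U):=(b_0U^{-1},\,b_1U^{-2},\,\dots,\,b_\ell U^{-2^\ell}),\qquad
\B'(U):=(b_0U^{-1},\,b_1b_0^{-2},\,\dots,\,b_\ell b_{\ell-1}^{-2}).
$$
We can pass from $\B(U)$ to $\B'(U)$ at cost $2\ell$ by changing the entries from right to left, and we can return at the same cost by changing them from left to right. So if $U\sim_kV$ modulo the first two relators, then $\B(U)$ can be replaced by $\B(V)$ at cost at most $4\ell+k$. The tuple $\B(1)$ consists of the new letters, and we obtain the trivialization
\begin{multline*}
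(R,S,\B(1))\to(R,S,\B(c))\to(R,\,b_\ell xb_\ell^{-1}y^{-1},\,\B(c))\to
(R,\,b_\ell xb_\ell^{-1}y^{-1},\,\B(x^2))\\
\to(R,xy^{-1},\B(x^2))\to(y,x,\B(x^2))\to(y,x,\B(1)).
\end{multline*}
Its six steps cost at most $4\ell+18$, $2$, $4\ell+2$, $2$, $3$ and $4\ell+2$.
\end{proof}

We turn to the lower bound. The next three lemmas will also be used in Sect.~3, so we work in a slightly more general setting. Let $\A=\{a_1,\dots,a_n\}$, where $a_1=x$ and $a_2=y$. Let $k\ge2$ and $c=x^ky^{-k}$, and let $H$ be a free abelian group, written multiplicatively, with basis $t_1,\dots,t_r$. Define
\begin{equation}\label{eL}
L:=\langle\, \FF(\A)*H \ \|\ [c,t_1],\dots,[c,t_r]\,\rangle .
\end{equation}
We say that a map $\Phi\colon\FF(\A)\to L$ {\em respects} a pair $(U,V)$ if $\Phi(UV)=\Phi(U)\Phi(V)$. The sign $\equiv$ stands for letter-by-letter equality of words.

\begin{lem}\label{L2}
Suppose that at most $p$ pairs of elements of $\FF(\A)$ are given and that $m\ge10^{6p+1}$ is an integer. Then there is a map $\Phi\colon\FF(\A)\to L$ with the following properties.
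\begin{enumerate}
\item[(a)] $\Phi(U^{-1})=\Phi(U)^{-1}$ for all $U$, and $\Phi(U)=U$ if $U$ has no subword $c^{\pm1}$.
\item[(b)] $\Phi$ respects each of the given pairs.
\item[(c)] $\Phi(c^{m^i})=c^{m^i}h_i$ for $i=1,\dots,r$, where $h_1,\dots,h_r\in H$ are linearly independent.
\end{enumerate}
\end{lem}

\begin{proof}
The word $c$ is written in the letters $x,y^{-1}$, the word $c^{-1}$ is written in the letters $x^{-1},y$, and no proper nonempty suffix of $c$ is a prefix of $c$. Therefore distinct occurrences of $c^{\pm1}$ in a reduced word are disjoint. Call a maximal run of adjacent occurrences a {\em block}. Every block has the form $c^j$ with $j\ne0$.

Let $\theta\colon\Z\to H$ be a function with $\theta(-j)=\theta(j)^{-1}$ for all $j$, so that $\theta(0)=1$. Define $\Phi(U)$ by replacing every block $c^j$ of the reduced word $U$ with $c^j\theta(j)$. Property (a) holds because $c$ commutes with $H$ in $L$. It remains to choose $\theta$.

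Consider first a reduced word $W\equiv XY$. If no block of $W$ has letters in both $X$ and $Y$, then $\Phi(W)=\Phi(X)\Phi(Y)$ for every $\theta$. Otherwise exactly one block does, and we can write
$$
X\equiv X'c^{i}D_1,\qquad Y\equiv D_2c^{j}Y',\qquad D_1D_2\equiv c^{e},\quad |e|\le1 ,
$$
where this block is $c^iD_1D_2c^j$. Here $D_1D_2$ is the occurrence of $c^{\pm1}$ that has letters in both $X$ and $Y$, if there is one, and is empty otherwise. The integers $i,j$ may be zero. Every occurrence of $c^{\pm1}$ in $X$ is also an occurrence in $W$. So the blocks of $X$ are the blocks of $W$ that lie in $X'$, together with $c^i$ if $i\ne0$, and similarly for $Y$. Hence
\begin{align*}
\Phi(X)\Phi(Y)&=\Phi(X')\,c^i\theta(i)\,D_1D_2\,c^j\theta(j)\,\Phi(Y')=\Phi(X')\,c^{i+e+j}\theta(i)\theta(j)\,\Phi(Y'),\\
\Phi(W)&=\Phi(X')\,c^{i+e+j}\theta(i+e+j)\,\Phi(Y').
\end{align*}
Thus $\Phi$ respects $(X,Y)$ provided that
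\begin{equation}\label{eth}
\theta(i+e+j)=\theta(i)\theta(j).
\end{equation}
The integers $i,e,j$ depend only on $X$ and $Y$.

For an arbitrary pair $(U,V)$, write $U\equiv U_1Z$ and $V\equiv Z^{-1}V_1$ with $U_1V_1$ reduced. By (a), $\Phi$ respects $(U,V)$ if it respects $(U_1,Z)$, $(Z^{-1},V_1)$ and $(U_1,V_1)$. Consequently, (b) follows from at most $3p$ equations of the form \eqref{eth}. Let $I$ be the set of all integers $i,j$ that appear in these equations. Then $|I|\le6p$.

Fix $s\in\{1,\dots,r\}$. By Dirichlet's theorem on simultaneous approximation, there is an integer $q_s$ with $1\le q_s\le10^{6p}$ such that $q_si/m^s$ is within $1/10$ of an integer for every $i\in I$. Put $\e_s:=q_s/m^s$ and note that $\e_s\le1/10$. For $j\in\Z$, let $\theta_s(j)$ be the integer nearest to $\e_sj$, with ties resolved towards zero. This is an odd function of $j$. If $i,j\in I$ and $|e|\le1$, then $\e_s(i+e+j)$ is within $3/10$ of $\theta_s(i)+\theta_s(j)$, and so $\theta_s(i+e+j)=\theta_s(i)+\theta_s(j)$. Therefore
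$$
\theta(j):=t_1^{\theta_1(j)}\cdots t_r^{\theta_r(j)}
$$
satisfies all the required equations, and (b) holds.

Finally, $\theta_s(m^s)=q_s\ne0$. For $i<s$ we have $\e_sm^i\le q_s/m\le1/10$, whence $\theta_s(m^i)=0$. So the matrix $(\theta_s(m^i))$ is triangular with nonzero diagonal, and (c) holds with $h_i:=\theta(m^i)$.
\end{proof}

Note that the bound on $m$ in Lemma~\ref{L2} depends on the number of pairs but not on the lengths of the words in them.

\begin{lem}\label{L3}
Suppose that an $n$-tuple $\R$ over $\FF(\A)$ is brought to $\R'$ by operations (T1)--(T3) at cost $N$. Then there is a list of at most $3N+2n$ pairs with the following property. If $\Phi\colon\FF(\A)\to L$ commutes with inversion and respects these pairs, then the tuple $\Phi(\R)$ can be brought to $\Phi(\R')$ by operations (T1)--(T3) in $L$.
\end{lem}

\begin{proof}
The product of a conjugate of $U^{\pm1}$ and a conjugate of $V^{\pm1}$ is conjugate to an element $UGV^{\delta}G^{-1}$, $\delta=\pm1$, or to the inverse of such an element. So, by induction on $N$, there are tuples $\R(0)=\R,\R(1),\dots,\R(N)$ with two properties. First, $\R(j+1)$ arises from $\R(j)$ by replacing an entry $U$ with some $UGV^{\delta}G^{-1}$, where $V$ is another entry. Second, every entry of $\R'$ has the form $GU^{\delta}G^{-1}$, where $U$ is the corresponding entry of $\R(N)$.

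For each of the $N$ replacements, take the pairs
$$
(G,V^\delta),\qquad (GV^\delta,G^{-1}),\qquad (U,GV^\delta G^{-1}).
$$
For each entry of $\R'$, take the pairs $(G,U^\delta)$ and $(GU^\delta,G^{-1})$. If $\Phi$ respects these, then the tuples $\Phi(\R(j))$ and $\Phi(\R')$ are related in $L$ in the same way, with $\Phi(G)$ in place of $G$.
\end{proof}

Let $k_0\ge2$ be a divisor of $k$, let $\Lambda:=(\Z/k_0)[H]$ be the group ring, and let $M$ be the free $\Lambda$-module with basis $e_1,\dots,e_n$. Since $ke_1-ke_2=0$, the assignments $a_i\mapsto(e_i,1)$ and $h\mapsto(0,h)$, $h\in H$, define a homomorphism
\begin{equation}\label{eM}
L\to M\rtimes H
\end{equation}
that sends $c$ to the identity. Let $L_0$ be the normal closure of $\A$ in $L$. On $L_0$, the map \eqref{eM} is a homomorphism $\partial\colon L_0\to M$. For an $n$-tuple $\W$ of elements of $L_0$, let $J(\W)$ be the $n\times n$ matrix over $\Lambda$ with rows $\partial W_1,\dots,\partial W_n$.

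\begin{lem}\label{L4}
An operation (T1)--(T3) in $L$ keeps the entries of $\W$ in $L_0$. It multiplies $J(\W)$ on the left by an elementary matrix or by a diagonal matrix with diagonal entries in $\pm H$.
\end{lem}

\begin{proof}
The subgroup $L_0$ is normal, $\partial$ is a homomorphism, and $\partial(GWG^{-1})=g\,\partial W$, where $g$ is the image of $G\in L$ in $H$.
\end{proof}

We can now finish the proof of Theorem~\ref{t1}. Keep the notation $R,S,T$ of Lemma~\ref{L1}, and consider a trivialization of $\PP_\ell$ by (T1)--(T4) of cost $N$. Give distinct names to all added letters, add them at the start, and never remove a letter. We obtain a sequence of operations (T1)--(T3) of cost $N$ that takes
$$
\R=(R,S,a_3,\dots,a_n)
$$
to a permutation $\R'$ of $(a_1,\dots,a_n)$. Suppose that the $i$th entry, $i\ge3$, takes part in no multiplication. Then it is always conjugate to $a_i^{\pm1}$, so its final value is $a_i$. We may delete this entry and erase the letter $a_i$ from all words. Hence we may assume that $n\le2N+2$.

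Take the pairs given by Lemma~\ref{L3}, together with
$$
(T,x),\qquad (Tx,T^{-1}),\qquad (TxT^{-1},y^{-1}).
$$
There are at most $p:=7N+7$ pairs in all. Assume that $m\ge10^{6p+1}$, and let $\Phi$ be the map of Lemma~\ref{L2} with $k=6$ and $r=1$. Then $\Phi$ fixes $R$ and all letters, and
$$
\Phi(S)=(Th)\,x\,(Th)^{-1}y^{-1},\qquad\mbox{where } h\in H,\ h\ne1 .
$$
Take $k_0=6$. The entries of $\Phi(\R)$ lie in $L_0$, and
$$
\det J(\Phi(\R))=\det\begin{pmatrix}2&-3\\ h&-1\end{pmatrix}=3h-2,\qquad \det J(\Phi(\R'))=\pm1 .
$$
By Lemmas~\ref{L3} and \ref{L4}, we have $3h-2=\pm g$ in $(\Z/6)[H]$ for some $g\in H$. Reduction modulo $2$ gives $g=h$, and reduction modulo $3$ gives $g=1$. This contradicts $h\ne1$.

It follows that $2^\ell=m<10^{42N+43}$. Since $\log_{10}2>3/10$, we get $N>\ell/140-2$. Together with Lemma~\ref{L1}, this proves Theorem~\ref{t1}. \qed

\begin{proof}[Proof of Corollary~\ref{c1}]
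Stabilize $\PP_\ell$ $n-2$ times. This does not change $d_s$ and does not increase $d$ or the area. So we obtain presentations of rank $n$ and area at most $8$ for which $d$ is finite and $d\ge d_s\ge\ell/140-2$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c2}]
Since $y\sim_71$ modulo $R$ and $S$, the three steps
$$
(R,S,1)\to(R,S,y)\to(R,x,y)\to(1,x,y)
$$
cost at most $7$, $1$ and $5$. On the other hand, $d_s(\PP_\ell)\to\infty$ by Theorem~\ref{t1}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c3}]
Let $R:=x^2y^{-3}$, and let $S\in F^*$ be represented by the sequence of the second relators of the presentations $\PP_\ell$. Then $S$ is the product of a conjugate of $x$ and $y^{-1}$. Since $\Area(\PP_\ell)\le8$ for all $\ell$, each of $x,y$ is a product of at most $8$ conjugates of $R^{\pm1},S^{\pm1}$ in $F^*$. So the two normal closures coincide. The group $F^* * \FF(b_1,\dots,b_j)$ maps naturally to the ultrapower of $\FF(x,y,b_1,\dots,b_j)$. Hence a sequence of operations of cost $N$ between the two tuples would give $d_s(\PP_\ell)\le N$ for infinitely many $\ell$, contrary to Theorem~\ref{t1}.
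\end{proof}

\section{The Power of One Stabilization}

The determinant used in Sect.~2 is unchanged by stabilizations, so it cannot separate $d$ from $d_s$. For this purpose we use a matrix of determinant one that is not a product of elementary and diagonal $2\times2$ matrices. Such matrices were found by Cohn \cite{Co} over polynomial rings and by Bachmuth and Mochizuki \cite{BM} over Laurent polynomial rings. Barmak \cite{Ba} applied them to presentations of $\Z\times\Z$.

In this section, $c=x^4y^{-4}$. For $\ell\ge1$ and $m=2^\ell$, set
$$
A:=c^{m},\qquad B:=c^{m^2},\qquad C:=c^{m^3},\qquad W:=C\,[xA,\,yB]\,C^{-1},
$$
and
\begin{equation}\label{eQ}
\QQ_\ell:=\langle\, x,y\,\|\, x[A,W],\ y[B,W]\,\rangle .
\end{equation}
We also consider one more operation, which is given no cost.
\begin{enumerate}
\item[(T5)] Apply an automorphism of the free group to all entries of the tuple.
\end{enumerate}

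\begin{thm}\label{t2}
$\rm{(a)}$ The presentation $\QQ_\ell$ has a trivialization by operations (T1)--(T4) that adds one letter and has cost at most $16$.

$\rm{(b)}$ Every trivialization of $\QQ_\ell$ by operations (T1)--(T3) and (T5) has cost at least $\ell/60-9$.

In particular, there is no function $f\colon\mathbb N\to\mathbb N$ such that $d(\PP)\le f(d_s(\PP))$ for all two-generator balanced presentations $\PP$ with $d_s(\PP)<\infty$.
\end{thm}

We need a version of the classical fact about matrices just mentioned, and we include its proof. Let $D$ be a commutative integral domain. A nonzero $2\times2$ matrix over $D[t^{\pm1}]$ is a finite sum $\sum_jX_jt^j$, where the $X_j$ are matrices over $D$. Its {\em leading coefficient} is the nonzero $X_j$ with $j$ largest.

\begin{lem}\label{L5}
Let $\Gamma$ be the subgroup of $\GL_2(D[t^{\pm1}])$ generated by $\GL_2(D)$ and $\Delta:=\diag(t,1)$. For every $X\in\Gamma$, the entries of the leading coefficient of $X$ generate a principal ideal of $D$.
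\end{lem}

\begin{proof}
Let $\Gamma_0:=\GL_2(D[t^{-1}])$. The matrix $t\Delta^{-1}$ is conjugate to $\Delta$ by a permutation matrix, so we can write
$$
X=t^{j}\,Y_0\Delta Y_1\Delta\cdots\Delta Y_q,\qquad j\in\Z,\quad Y_0,\dots,Y_q\in\Gamma_0 .
$$
Choose such an expression with $q$ minimal, and let $\bar Y_i\in\GL_2(D)$ be the constant term of $Y_i$. If $q=0$, then the leading coefficient of $X$ is $\bar Y_0$, whose entries generate $D$. Let $q\ge1$.

Suppose that the upper left entry of $\bar Y_i$ is zero for some $i$ with $0<i<q$. Writing $Y_i=(y_{uv})$, we have
$$
\Delta Y_i\Delta=t\begin{pmatrix}t\,y_{11}&y_{12}\\ y_{21}&t^{-1}y_{22}\end{pmatrix}.
$$
The displayed matrix has entries in $D[t^{-1}]$ and the same determinant as $Y_i$, so it belongs to $\Gamma_0$. This contradicts the minimality of $q$. Hence the product $\lambda$ of the upper left entries of $\bar Y_1,\dots,\bar Y_{q-1}$ is nonzero.

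Let $E:=\diag(1,0)$, the constant term of $t^{-1}\Delta$. The matrix $t^{-j-q}X$ has entries in $D[t^{-1}]$, and its constant term is
$$
\bar Y_0E\bar Y_1E\cdots E\bar Y_q=\lambda\,\bar Y_0E\bar Y_q\ne0 .
$$
This is the leading coefficient of $X$. Since $\bar Y_0$ and $\bar Y_q$ are invertible, its entries generate the ideal $\lambda D$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t2}]
(a) For a word $U$, let $\R_U:=(x[A,U],\,y[B,U])$. Thus $\R_W$ is the pair of relators in \eqref{eQ}. Modulo $\R_U$ we have $xA\sim_1UAU^{-1}$ and $yB\sim_1UBU^{-1}$. Since $A$ and $B$ commute in the free group, it follows that
$$
W\ \sim_4\ CU[A,B]U^{-1}C^{-1}=1\qquad\mbox{modulo }\R_U ,
$$
whatever the word $U$ may be. Add a letter $z$. Then each of the four steps
$$
(\R_W,z)\to(\R_W,zW^{-1})\to(\R_z,zW^{-1})\to(\R_z,z)\to(x,y,z)
$$
costs at most $4$.

\smallskip

(b) Consider a trivialization of cost $N$ by (T1)--(T3) and (T5). We can omit an operation (T5) if we apply the inverse automorphism to all later tuples. So $\R_W$ is brought by (T1)--(T3), at cost $N$, to a basis $(U,V)$ of $\FF(x,y)$. By a theorem of Nielsen \cite[Theorem~3.9]{MKS}, every such basis satisfies
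\begin{equation}\label{eN}
[U,V]=G\,[x,y]^{\pm1}G^{-1}
\end{equation}
for some $G\in\FF(x,y)$.

We make a list of pairs. The word $W$ is a product of ten factors from $\{x,y,A,B,C\}^{\pm1}$, and each relator is a product of five factors from $\{x,y,A,B,W\}^{\pm1}$. Multiplying these out from left to right gives $9+4+4$ pairs. The two sides of \eqref{eN} give $3+2$ pairs, with $[x,y]^{\pm1}$ counted as one factor. Lemma~\ref{L3} gives at most $3N+4$ more. So there are at most $p:=3N+26$ pairs. Assume that $m\ge10^{6p+1}$, and let $\Phi$ be the map of Lemma~\ref{L2} with $n=2$, $k=4$ and $r=3$. Then
$$
\Phi(A)=A\alpha,\qquad\Phi(B)=B\beta,\qquad\Phi(C)=C\gamma,
$$
where $\alpha,\beta,\gamma\in H$ are linearly independent. The pair $\Phi(\R_W)$ is given by the same formulas as $\R_W$, with these three elements in place of $A,B,C$.

Take $k_0=2$, so that $\Lambda=\Ft[H]$, and put $a:=1+\alpha$, $b:=1+\beta$. The homomorphism \eqref{eM} sends $xA\alpha$ to $(e_1,\alpha)$ and $yB\beta$ to $(e_2,\beta)$. The commutator of these images is $(be_1+ae_2,1)$. The element $\Phi(W)$ and the entries of $\Phi(\R_W)$ lie in $L_0$, because $L/L_0=H$ is abelian. We obtain $\partial\Phi(W)=\gamma(be_1+ae_2)$ and
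\begin{equation}\label{eJ}
J:=J(\Phi(\R_W))=\begin{pmatrix}1&0\\0&1\end{pmatrix}+\gamma\begin{pmatrix}ab&a^2\\ b^2&ab\end{pmatrix}.
\end{equation}

By Lemmas~\ref{L3} and \ref{L4}, the elements $\Phi(U),\Phi(V)$ also lie in $L_0$. We claim that
\begin{equation}\label{eUV}
J(\Phi(U),\Phi(V))\in g\cdot\GL_2(\Ft)\quad\mbox{for some } g\in H .
\end{equation}
To see this, form the algebra $\Ft\oplus M\oplus(M\otimes_{\Ft}M)$, the tensor algebra of the $\Ft$-vector space $M$ with all terms of degree at least $3$ set to zero. Its elements with constant term $1$ form a group $K$ on which $H$ acts. Since $(1+e_i)^4=1$, the assignments $x\mapsto1+e_1$, $y\mapsto1+e_2$ and $h\mapsto h$ define a homomorphism $L\to K\rtimes H$. It sends $Z\in L_0$ to an element of $K$ whose term of degree one is $\partial Z$. If two elements of $K$ have terms $u,v$ of degree one, then their commutator is $1+u\otimes v+v\otimes u$, which is central in $K$ and equal to its inverse.

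By the choice of the pairs, \eqref{eN} gives $[\Phi(U),\Phi(V)]=\Phi(G)[x,y]^{\pm1}\Phi(G)^{-1}$. Let $g$ be the image of $\Phi(G)$ in $H$, and let $u:=\partial\Phi(U)$, $v:=\partial\Phi(V)$. Then
$$
u\otimes v+v\otimes u=ge_1\otimes ge_2+ge_2\otimes ge_1 .
$$
Applying $\Ft$-linear functionals to the first tensor factor, we see that $ge_1$ and $ge_2$ lie in the $\Ft$-span of $u,v$. Hence $u,v$ is a basis of the $\Ft$-span of $ge_1,ge_2$, which is \eqref{eUV}.

Choose an epimorphism $\nu\colon H\to\Z$ with $\nu(\alpha)=\nu(\beta)=0$ and $\nu(\gamma)>0$, and choose $t\in H$ with $\nu(t)=1$. Let $H_0:=\ker\nu\cong\Z^2$ and $D:=\Ft[H_0]$, so that $\Lambda=D[t^{\pm1}]$. The group $\Gamma$ of Lemma~\ref{L5} contains all diagonal matrices with diagonal entries in $H$. It also contains all elementary matrices over $\Lambda$, since these are products of conjugates of elementary matrices over $D$ by powers of $\Delta$. By \eqref{eUV} and Lemmas~\ref{L3} and \ref{L4}, we conclude that $J\in\Gamma$.

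However, by \eqref{eJ}, the entries of the leading coefficient of $J$ generate the square of the ideal $(a,b)$ of $D$. The ring $D/(a,b)=\Ft[H_0/\langle\alpha,\beta\rangle]$ is finite and nonzero. So $(a,b)^2$ is a proper ideal of height two in the Laurent polynomial ring $D$, and by Krull's principal ideal theorem it is not principal. This contradicts Lemma~\ref{L5}.

It follows that $2^\ell=m<10^{18N+157}$, whence $N>\ell/60-9$.
\end{proof}

We close by stating what remains open. The maps of Lemma~\ref{L2} exist only when the number of prescribed products is small compared with $\log m$. So the method says nothing about long trivializations of a fixed presentation, and it does not produce a counterexample to either form of the AC-conjecture. For $\PP_\ell$ this limitation is real, since the bounds on $d_s$ in Theorem~\ref{t1} agree up to a constant factor. For $\QQ_\ell$ we know no upper bound on $d$ at all. It would be interesting to decide whether $d(\QQ_\ell)$ is finite for large $\ell$. If it is not, then the AC-conjecture fails in rank two for a presentation that one stabilization makes easy.

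\begin{thebibliography}{99}

\bibitem{AK} S. Akbulut and R. Kirby, {\em A potential smooth counterexample in dimension 4 to the Poincar\'e conjecture, the Schoenflies conjecture, and the Andrews--Curtis conjecture}, Topology {\bf 24} (1985), 375--390.

\bibitem{AC65} J. J. Andrews and M. L. Curtis, {\em Free groups and handlebodies}, Proc. Amer. Math. Soc. {\bf 16} (1965), 192--195.

\bibitem{AC66} J. J. Andrews and M. L. Curtis, {\em Extended Nielsen operations in free groups}, Amer. Math. Monthly {\bf 73} (1966), 21--28.

\bibitem{BM} S. Bachmuth and H. Y. Mochizuki, {\em $E_2\ne SL_2$ for most Laurent polynomial rings}, Amer. J. Math. {\bf 104} (1982), 1181--1189.

\bibitem{Ba} J. A. Barmak, {\em An exotic presentation of $\Z\times\Z$ and the Andrews--Curtis conjecture}, Algebr. Geom. Topol. {\bf 25} (2025), 345--355.

\bibitem{BLM} A. V. Borovik, A. Lubotzky and A. G. Myasnikov, {\em The finitary Andrews--Curtis conjecture}, Progr. Math. {\bf 248}, Birkh\"auser, 2005, 15--30.

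\bibitem{Br} M. R. Bridson, {\em The complexity of balanced presentations and the Andrews--Curtis conjecture}, arXiv:1504.04187.

\bibitem{Bu} V. K. Bulitko, {\em Equations and inequalities in a free group and a free semigroup}, Tul. Gos. Ped. Inst. Uchen. Zap. Mat. Kafedr. {\bf 2} (1970), 242--252.

\bibitem{Co} P. M. Cohn, {\em On the structure of the $GL_2$ of a ring}, Publ. Math. Inst. Hautes \'Etudes Sci. {\bf 30} (1966), 5--53.

\bibitem{Iv} S. V. Ivanov, {\em On conjectures of Andrews and Curtis}, Proc. Amer. Math. Soc. {\bf 146} (2018), 2283--2298.

\bibitem{La} M. Lackenby, {\em The stable Andrews--Curtis conjecture and thickenable presentations of the trivial group}, arXiv:2606.06122.

\bibitem{Li} B. Lishak, {\em Balanced finite presentations of the trivial group and geometry of four-dimensional manifolds}, J. Topol. Anal. {\bf 9} (2017), 363--378.

\bibitem{Lu} M. Lustig, {\em Nielsen equivalence and simple homotopy type}, Proc. London Math. Soc. (3) {\bf 62} (1991), 537--562.

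\bibitem{Ly} R. C. Lyndon, {\em Groups with parametric exponents}, Trans. Amer. Math. Soc. {\bf 96} (1960), 518--533.

\bibitem{MKS} W. Magnus, A. Karrass and D. Solitar, {\em Combinatorial group theory}, Interscience, 1966.

\bibitem{Me} W. Metzler, {\em \"Uber den Homotopietyp zweidimensionaler CW-Komplexe und Elementartransformationen bei Darstellungen von Gruppen durch Erzeugende und definierende Relationen}, J. Reine Angew. Math. {\bf 285} (1976), 7--23.

\bibitem{My} A. G. Myasnikov, {\em Extended Nielsen transformations and the trivial group}, Mat. Zametki {\bf 35} (1984), 491--495.

\bibitem{Ro} P. Rolli, {\em Quasi-morphisms on free groups}, arXiv:0911.4234.

\bibitem{SC} I. Sadofschi Costa, {\em Counterexamples to the relative Andrews--Curtis conjecture}, arXiv:2612.45227.

\bibitem{Un} {\em Undecidability in two-relator presentations and four-manifolds}, preprint, arXiv:2612.23192.

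\end{thebibliography}

\end{document}
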